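\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}
\def\T{\mathbb T}\def\Z{\mathbb Z}\def\N{\mathbb N}\def\R{\mathbb R}
\def\Tr{\mathcal T}\def\cM{\mathcal M}
\def\bW{\mathbf W}\def\bH{\mathbf H}
\def\e{\varepsilon}\def\ta{\theta}\def\Ld{\Lambda}

\begin{document}

\title{Optimal sampling recovery in $L_p$ of functions with mixed smoothness}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine the order of the optimal error of recovery in $L_p$, from $m$ function values, of periodic $d$-variate functions with mixed derivative of order $r$ bounded in $L_p$. For all $1<p<\infty$ and $r>\max(1/p,1/2)$ it is $m^{-r}(\log m)^{r(d-1)}$, the order of the widths of the class. It is attained by an explicit linear algorithm that does not depend on $p$. To our knowledge, this order was previously known only for $p=2$, by a nonconstructive argument based on the solution of the Kadison--Singer problem.
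\end{abstract}

\section{Introduction}

Let us first fix the notation. Let $d\ge2$ and $\T^d=\R^d/\Z^d$. We identify functions on $\T^d$ with $1$-periodic functions on $\R^d$, and $\|\cdot\|_p$ is the norm of $L_p(\T^d)$. For $u\in\Z_+^d$ put $|u|=u_1+\dots+u_d$ and
\[
\rho(u)=\{k\in\Z^d:\ [2^{u_a-1}]\le|k_a|<2^{u_a},\ a=1,\dots,d\},\quad
\delta_uf=\sum_{k\in\rho(u)}\hat f(k)e^{2\pi i(k,x)}.
\]
The set $Q_n=\bigcup_{|u|\le n}\rho(u)$ is the step hyperbolic cross, and $|Q_n|\asymp 2^nn^{d-1}$. The space of trigonometric polynomials with frequencies in $Q_n$ is denoted by $\Tr(Q_n)$. For $1<p<\infty$ and $r>0$ let
\[
\|f\|_{W^r_p}=\Bigl\|\Bigl(\sum_u2^{2r|u|}|\delta_uf|^2\Bigr)^{1/2}\Bigr\|_p,\qquad
\|f\|_{H^r_p}=\sup_u2^{r|u|}\|\delta_uf\|_p .
\]
These are equivalent to the usual norms of the Sobolev and Nikol'skii spaces of mixed smoothness (see \cite[Ch.~3]{DTU}). The unit balls are denoted by $\bW^r_p$ and $\bH^r_p$. If $r>1/p$, then for $f$ in either space the series $\sum_u\delta_uf$ converges absolutely and uniformly, so $f$ is continuous.

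\medskip
\noindent{\bf Sampling recovery problem.} For a class $F\subset C(\T^d)$, find the order of
\[
\varrho_m(F,L_q)=\inf_{\xi^\nu\in\T^d,\ \psi_\nu\in L_q}\ \sup_{f\in F}\Bigl\|f-\sum_{\nu=1}^mf(\xi^\nu)\psi_\nu\Bigr\|_q .
\]
We write $\varrho^o_m(F,L_q)$ for the analogous quantity in which an arbitrary, possibly nonlinear, map is applied to $(f(\xi^1),\dots,f(\xi^m))$.

\medskip
\noindent{\bf Marcinkiewicz problem.} For a finite dimensional space $X\subset C(\T^d)$, find few points $\xi^\nu$ and weights $\lambda_\nu>0$ such that
\begin{equation}\label{MZ}
C_1\|f\|_p^p\le\sum_{\nu=1}^m\lambda_\nu|f(\xi^\nu)|^p\le C_2\|f\|_p^p,\qquad f\in X.
\end{equation}

\medskip
The first problem is one of the main reasons for studying the second; see \cite{T21} and the surveys \cite{DT,KU2}. Its central case is that of $\varrho_m(\bW^r_p,L_p)$, which is on the list of outstanding open problems in \cite[Open Problem 1.4]{DTU}. The classical method is Smolyak's sparse grid algorithm \cite{Sm,T85}, and it gives the following bound.

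\begin{thm}[see \cite{BU,Du}]\label{T-Sm}
If $1<p<\infty$ and $r>\max(1/p,1/2)$, then
\[
\varrho_m(\bW^r_p,L_p)\le Cm^{-r}(\log m)^{(r+1/2)(d-1)}.
\]
\end{thm}

The Kolmogorov width of $\bW^r_p$ in $L_p$ is smaller than this bound by the factor $(\log m)^{(d-1)/2}$. For $p=2$ the gap was narrowed in \cite{KU1,NSU} and closed by Dolbeault, Krieg and Ullrich.

\begin{thm}[\cite{DKU}]\label{T-DKU}
If $r>1/2$, then $\varrho_m(\bW^r_2,L_2)\asymp m^{-r}(\log m)^{r(d-1)}$.
\end{thm}

The proof uses least squares and a discretization of the $L_2$ norm with the optimal number of points. The existence of these points comes from the theorem of Marcus, Spielman and Srivastava \cite{MSS}.

It is natural to try the same route for $p\ne2$. Dai, Prymak, Shadrin, Temlyakov and Tikhonov \cite{DPSTT} used entropy numbers to prove \eqref{MZ} for $1\le p\le2$ and every $N$-dimensional $X$, with $m\le CN\log^3N$. The logarithms have recently been removed \cite{RR,DK}. For $p>2$, however, \eqref{MZ} cannot hold for $X=\Tr(Q_n)$ with $m\le C|Q_n|$ (Proposition \ref{P-MZ} below). As far as we know, the order of $\varrho_m(\bW^r_p,L_p)$ has remained unknown for every $p\in(1,\infty)$ other than $2$, and no explicit algorithm of optimal order has been known even for $p=2$.

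In this paper we settle both questions for $r>\max(1/p,1/2)$. The results are stated in Section \ref{S2} and proved in Sections \ref{S3}--\ref{S5}. Section \ref{S6} compares the method with earlier ones and lists the cases that remain open.

The letters $C$ and $c_0$ stand for positive constants that may change from line to line and never depend on $f$, $m$, $n$ or the summation indices. All boxes have sides parallel to the axes.

\section{Main results}\label{S2}

Our first theorem provides the algorithm.

\begin{thm}\label{T1}
Fix an integer $\ell\ge2$ and a number $\gamma\in(0,1)$. For every $n\in\N$ there is an explicit linear operator $A_n:C(\T^d)\to C(\T^d)$ with the following properties.
\begin{enumerate}
\item[\rm(i)] $A_nf$ depends only on the values of $f$ on a fixed set of at most $C(d,\ell,\gamma)\,2^nn^{d-1}$ points.
\item[\rm(ii)] If $1<p<\infty$ and $\max\bigl(\frac1p,\frac1{2\gamma}\bigr)<r<\ell-1$, then
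\begin{equation}\label{main}
\|f-A_nf\|_p\le C(d,\ell,\gamma,p,r)\,2^{-rn}\|f\|_{W^r_p}.
\end{equation}
\end{enumerate}
\end{thm}

Together with known lower bounds for entropy numbers, it gives the right orders.

\begin{thm}\label{T2}
Let $1<p<\infty$, $1\le q\le p$, $r>\max(1/p,1/2)$ and $m\ge2$. Then
\begin{equation}\label{W}
\varrho_m(\bW^r_p,L_q)\asymp\varrho^o_m(\bW^r_p,L_q)\asymp m^{-r}(\log m)^{r(d-1)}.
\end{equation}
If in addition $p\ge2$, then
\begin{equation}\label{H}
\varrho_m(\bH^r_p,L_q)\asymp\varrho^o_m(\bH^r_p,L_q)\asymp m^{-r}(\log m)^{(r+1/2)(d-1)}.
\end{equation}
\end{thm}

The lower bounds are proved for arbitrary continuous linear functionals in place of point evaluations. Thus, on these classes, function values are as good in order as any linear information.

The third theorem shows that the recovery can be done by a projection onto the hyperbolic cross polynomials. It uses a number of points proportional to the dimension, and its error on $\bW^r_p$ has the same order as that of the Fourier sums.

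\begin{thm}\label{T3}
Let $1<p<\infty$ and $r>\max(1/p,1/2)$. For every $n\in\N$ there is a linear operator $\Pi_n:C(\T^d)\to\Tr(Q_n)$, using the values of $f$ at no more than $C|Q_n|$ explicit points, such that $\Pi_nt=t$ for $t\in\Tr(Q_n)$ and
\[
\|f-\Pi_nf\|_p\le C2^{-rn}\|f\|_{W^r_p}.
\]
\end{thm}

We now describe the idea behind Theorem \ref{T1}. Write $f=\sum_sq_sf$, where $q_sf$ is computed from the values of $f$ on the grid with steps $2^{-s_1},\dots,2^{-s_d}$. Smolyak's algorithm keeps the terms with $|s|\le n$. Each omitted term has components at all lower frequencies. The components coming from the roughly $n^{d-1}$ terms of one level can add up, and this causes the extra factor in Theorem \ref{T-Sm}.

We recover these components by numerical integration. The key ingredient is a decomposition of the identity (Lemma \ref{L-dec}) that collects the terms $q_sf$ into groups. Consider a group with $H$ terms on each level.
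\begin{itemize}
\item The sum of the group can be evaluated at any point from $O(1)$ values of $f$.
\item Its low frequency part can be computed by a Frolov formula with $2^nH^\gamma$ nodes, with error of order $2^{-rn}H^{1/2-\gamma r}$.
\item Groups of the same shape contribute to different wavelet blocks, so their errors combine through a square function. Only $O(n^{d-1}/H)$ of them need a cubature.
\end{itemize}
When $1/(2r)<\gamma<1$, both the errors and the numbers of nodes form convergent geometric series over the shapes.

Finally, the following simple observation explains why Theorem \ref{T3} cannot come from \eqref{MZ} when $p>2$.

\begin{prop}\label{P-MZ}
If \eqref{MZ} holds for $X=\Tr(Q_n)$ and some $p\in(2,\infty)$, then $m\ge c_0(C_1/C_2)\,|Q_n|\,n^{(d-1)(p-2)}$.
\end{prop}

\begin{proof}
The sharp Nikol'skii inequality for $\Tr(Q_n)$ (see \cite[Ch.~2]{DTU}) provides $t\in\Tr(Q_n)$ with $\|t\|_p=1$ and $|t(0)|^p\ge c_02^nn^{(d-1)(p-1)}$. Applying \eqref{MZ} to $t(\cdot-\xi^\nu)$ gives $\lambda_\nu\le C_2|t(0)|^{-p}$. Applying it to $f=1$ gives $\sum_\nu\lambda_\nu\ge C_1$.
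\end{proof}

\section{Proof of Theorem \ref{T1}}\label{S3}

The operator $A_n$ will depend only on $d,\ell,\gamma$ and $n$. For the estimates, fix $p$ and $r$ as in (ii), and choose $\tau$ with
\begin{equation}\label{tau}
\max(1,1/r)<\tau<\min(p,2).
\end{equation}
Let $\cM g(x)$ be the supremum of the averages of $|g|$ over the boxes in $\R^d$ containing $x$, and let $\cM_\tau g=(\cM|g|^\tau)^{1/\tau}\ge\cM g$. The Fefferman--Stein inequality \cite{FS} in $L_{p/\tau}(\ell_{2/\tau})$, applied in each variable in turn, gives
\begin{equation}\label{FS}
\Bigl\|\Bigl(\sum_i(\cM_\tau g_i)^2\Bigr)^{1/2}\Bigr\|_p\le C\Bigl\|\Bigl(\sum_i|g_i|^2\Bigr)^{1/2}\Bigr\|_p .
\end{equation}

\subsection{Wavelet projections and sampling operators}

Let $\phi\in C^\ell(\R)$ be a real, compactly supported, orthonormal Daubechies scaling function that reproduces polynomials of degree less than $\ell$ (see \cite{Da}). Put $\phi_{j,k}(x)=\phi(2^jx-k)$ and
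\[
E_0=0,\qquad E_jg=\sum_{k\in\Z}2^j\Bigl(\int_\R g\,\phi_{j,k}\Bigr)\phi_{j,k}\quad(j\ge1).
\]
The sum is locally finite. The formula also defines $E_j\nu$ for a locally finite measure $\nu$, and $E_j$ preserves periodicity. On $L_2(\T)$ the $E_j$ are nested orthogonal projections. Let $\Delta_j=E_{j+1}-E_j$ for $j\ge0$. The periodized wavelets form an unconditional basis of $L_v(\T)$ for $1<v<\infty$ (see \cite{Me}), so
\begin{equation}\label{unc}
\Bigl\|\sum_j\e_j\Delta_jg\Bigr\|_v\le C\|g\|_v,\qquad\e_j\in\{0,\pm1\}.
\end{equation}
A superscript $(b)$ means that a univariate operator acts in the variable $x_b$. An operator with a vector index is the tensor product; for example, $E_c=\prod_bE^{(b)}_{c_b}$. Similarly, $\phi_{s,k}(x)=\prod_b\phi_{s_b,k_b}(x_b)$.

\begin{lem}\label{L-LP}
Fix $a\in\{1,\dots,d\}$. For each $b\neq a$ let $\mathcal J_b$ be a family of pairwise disjoint finite subsets of $\Z_+$. For $J\in\prod_{b\ne a}\mathcal J_b$ put $P_J=\prod_{b\ne a}\sum_{j\in J_b}\Delta_j^{(b)}$. Then for every finite family $v_J\in L_p(\T^d)$,
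\[
\Bigl\|\sum_JP_Jv_J\Bigr\|_p\le C(d,\ell,p)\Bigl\|\Bigl(\sum_J|v_J|^2\Bigr)^{1/2}\Bigr\|_p .
\]
\end{lem}

\begin{proof}
Let $1/p+1/p'=1$, and let $\e_{b,J_b}$ be independent random signs. Applying \eqref{unc} in each variable, we get $\|\sum_J(\prod_b\e_{b,J_b})P_Jg\|_{p'}\le C\|g\|_{p'}$. Khintchine's inequality for products of independent Rademacher systems then gives $\|(\sum_J|P_Jg|^2)^{1/2}\|_{p'}\le C\|g\|_{p'}$. The $P_J$ are self-adjoint, so the lemma follows by duality.
\end{proof}

Choose $\alpha_0,\dots,\alpha_{\ell-1}$ so that $\sum_i\alpha_iP(i)=\int_\R P\phi$ for all polynomials $P$ of degree less than $\ell$. Define
\[
I_0=0,\qquad I_jg=\sum_{k\in\Z}\Bigl(\sum_{i=0}^{\ell-1}\alpha_i\,g\bigl(2^{-j}(k+i)\bigr)\Bigr)\phi_{j,k}\quad(j\ge1),
\]
and $q_s=I_s-I_{s-1}$ for $s\ge1$. We need three properties of these operators.
\begin{enumerate}
\item[(I1)] $I_jg(x)$ is a linear combination, with bounded coefficients, of at most $C$ values of $g$. They are taken at points of $2^{-j}\Z$ within distance $C2^{-j}$ of $x$.
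\item[(I2)] For $j\ge1$, $I_j$ agrees with $E_j$ on polynomials of degree less than $\ell$, and so reproduces them. Hence $q_s$ annihilates these polynomials for $s\ge2$.
\item[(I3)] $E_sq_s=q_s$, that is, $q_s=\sum_{0\le j<s}\Delta_jq_s$.
\end{enumerate}
For $s\in\N^d$ and $f\in C(\T^d)$, property (I3) allows us to write
\[
q_sf=\sum_{k\in\Z^d}\beta_{s,k}\,\phi_{s,k},\qquad\beta_{s,k}=2^{|s|}\int_{\R^d}(q_sf)\,\phi_{s,k}.
\]
Let $F_s$ be the periodic step function equal to $|\beta_{s,k}|$ on the cell $\prod_a2^{-s_a}[k_a,k_a+1)$.

The next lemma is a version of the sampling representations in \cite{BU,Du}. We prove it for our operators.

\begin{lem}\label{L-rep}
If $\|f\|_{W^r_p}<\infty$, then
\begin{equation}\label{rep}
\Bigl\|\Bigl(\sum_{s\in\N^d}2^{2r|s|}F_s^2\Bigr)^{1/2}\Bigr\|_p\le C\|f\|_{W^r_p},
\end{equation}
and $f=\sum_{s\in\N^d}q_sf$, with absolute convergence in $L_p$.
\end{lem}

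\begin{proof}
Let $t=\delta_uf$. We first check the Peetre type inequality
\begin{equation}\label{peetre}
|\partial^\alpha t(z)|\le C2^{(\alpha,u)}\prod_a\bigl(1+2^{u_a}|z_a-x_a|\bigr)^{1/\tau}\,\cM_\tau t(x),\qquad x,z\in\R^d,
\end{equation}
for $\alpha\in\{0,\dots,\ell\}^d$. Write $t$ as the convolution of $t$ with a dilated Schwartz function whose Fourier transform equals $1$ on $[-1,1]^d$. By H\"older's inequality,
\[
2^{-\tau(\alpha,u)}|\partial^\alpha t(z)|^\tau\le C\sum_{i\in\Z_+^d}2^{|u|-2|i|}\int_{\{y:\ |y_a-z_a|\le2^{i_a-u_a}\ \forall a\}}|t(y)|^\tau\,dy .
\]
The $i$th domain of integration lies in the box centered at $x$ with sides $2(2^{i_a-u_a}+|z_a-x_a|)$. This gives \eqref{peetre}.

Now let $|y_a-x_a|\le C2^{-s_a}$ for all $a$, and put $e=\{a:s_a>u_a,\ s_a\ge2\}$. In the variables $a\in e$ use (I1), (I2) and Taylor's formula with integral remainder. In the other variables use (I1). This bounds $|q_st(y)|$ by $C\prod_{a\in e}2^{-\ell s_a}$ times the supremum of $|(\prod_{a\in e}\partial_a^\ell)t(z)|$ over $|z_a-x_a|\le C2^{-s_a}$. By \eqref{peetre},
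\[
|q_s\delta_uf(y)|\le C\prod_a\eta(s_a-u_a)\,\cM_\tau\delta_uf(x),\qquad
\eta(i)=\begin{cases}2^{-\ell i},&i>0,\\2^{-i/\tau},&i\le0.\end{cases}
\]
The value $F_s(x)$ is at most $C$ times the supremum of $|q_sf(y)|$ over such $y$. Therefore
\[
2^{r|s|}F_s\le C\sum_u\Bigl(\prod_a2^{r(s_a-u_a)}\eta(s_a-u_a)\Bigr)\,2^{r|u|}\cM_\tau\delta_uf .
\]
The sequence $2^{ri}\eta(i)$ is summable over $\Z$, because $1/\tau<r<\ell$. Young's inequality in $\ell_2(\Z^d)$ and \eqref{FS} give \eqref{rep}.

In particular, $\|q_sf\|_p\le C\|F_s\|_p\le C2^{-r|s|}\|f\|_{W^r_p}$, so the series converges absolutely. Its partial sums over the cubes $\{1,\dots,j\}^d$ are $I_{(j,\dots,j)}f$. By (I1) and (I2), they converge uniformly to the continuous function $f$.
\end{proof}

\subsection{Frolov's cubature formula}

Let $\Ld\subset\R^d$ be the ring of integers of a totally real number field of degree $d$, under its $d$ real embeddings. The dual lattice $\Ld^*$ is a fractional ideal of the same field. Hence
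\begin{equation}\label{adm}
|v_1\cdots v_d|\ge c_0\qquad\text{for all nonzero }v\in\Ld\cup\Ld^*.
\end{equation}
By \eqref{adm}, a box of volume less than $c_0$ contains at most one point of each of these lattices. So a box of volume $V$ contains at most $C(1+V)$ of their points.

Fix a nonnegative $w\in C_c^\infty(\R^d)$ with $\sum_{z\in\Z^d}w(\cdot+z)=1$. For real $L\ge0$ let $\Ld_L=2^{-L/d}\Ld$, and define the periodic measure
\[
\mu_L=\det(\Ld_L)\sum_{v\in\Ld_L}\ \sum_{z\in\Z^d}w(v)\,\mathbf 1_{v+z},
\]
where $\mathbf 1_y$ is the unit mass at $y$. This is Frolov's formula \cite{Fr}, periodized as in \cite{NUU}. The following properties are standard.

\begin{lem}\label{L-Fr}
Let $A\ge1$. The following hold with constants that depend on $A$ but not on $L$ or $s$.
\begin{enumerate}
\item[\rm(i)] The measure $\mu_L$ has at most $C2^L$ atoms in $[0,1)^d$. Also $\mu_L(R)\le C(|R|+2^{-L})$ for every box $R$ with sides at most $A$.
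\item[\rm(ii)] Let $s\in\N^d$ and $|s|\le L$. Let $\Theta$ be supported in a box with sides $A2^{-s_a}$. Suppose that for all $\alpha\in\{0,\dots,\ell\}^d$ the derivative $\partial^\alpha\Theta$ is continuous and $|\partial^\alpha\Theta|\le2^{(\alpha,s)}$. Then
\[
\Bigl|\int_{\R^d}\Theta\,d\mu_L-\int_{\R^d}\Theta\,dx\Bigr|\le C2^{-|s|}\,2^{-(\ell-1)(L-|s|)}.
\]
\end{enumerate}
\end{lem}

\begin{proof}
Only boundedly many integer translates of $\operatorname{supp}w$ meet a box with sides at most $A$. Thus (i) follows from the bound for the number of lattice points in a box.

For (ii), the difference is the sum, over boundedly many $z\in\Z^d$, of
\[
\det(\Ld_L)\sum_{v\in\Ld_L}\Theta_z(v)-\int_{\R^d}\Theta_z\,dx,\qquad\Theta_z=w\,\Theta(\cdot+z).
\]
Integration by parts gives $|\widehat{\Theta_z}(k)|\le C2^{-|s|}\prod_a(1+2^{-s_a}|k_a|)^{-\ell}$.

For $i\in\Z_+^d$, let $N_i$ be the number of nonzero $k\in2^{L/d}\Ld^*$ with $|k_a|\le2^{s_a+i_a}$ for all $a$. Put $D=L-|s|\ge0$. By \eqref{adm}, $N_i=0$ if $|i|<D-C$, and $N_i\le C2^{|i|-D}$ in all cases. Hence
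\begin{align*}
\sum_{k\in2^{L/d}\Ld^*\setminus\{0\}}|\widehat{\Theta_z}(k)|
&\le C2^{-|s|}\sum_i2^{-\ell|i|}N_i\\
&\le C2^{-|s|}(D+1)^{d-1}2^{-\ell D}\le C2^{-|s|}2^{-(\ell-1)D}.
\end{align*}
The Poisson summation formula completes the proof.
\end{proof}

We use $\mu_L$ to compute wavelet projections. Put
\[
\omega(t)=\begin{cases}2^{(\ell-1)t},&t\le0,\\2^{t/\tau},&t>0.\end{cases}
\]

\begin{lem}\label{L-loc}
Let $c,s\in\N^d$ satisfy $c_a\le s_a$ for all $a$, and let $g=q_sf$. Then, at every point,
\begin{equation}\label{loc1}
|E_cg|\le C\cM_\tau F_s .
\end{equation}
If moreover $|c|\le L$, then
\begin{equation}\label{loc2}
|E_cg-E_c(g\,\mu_L)|\le C\,\omega(|s|-L)\,\cM_\tau F_s .
\end{equation}
\end{lem}

\begin{proof}
Fix $x$. We have $E_c\nu(x)=2^{|c|}\int K\,d\nu$, where $K(y)=\sum_k\phi_{c,k}(x)\phi_{c,k}(y)$. The function $K$ is supported in a box $U$ centered at $x$ with sides $C2^{-c_a}$. It satisfies $|\partial^\alpha K|\le C2^{(\alpha,c)}$ for $\alpha\in\{0,\dots,\ell\}^d$.

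Let $\mathcal K$ be the set of $k$ for which the support of $\phi_{s,k}$ meets $U$. Since $c_a\le s_a$, the cells corresponding to $k\in\mathcal K$ lie in a bounded dilate of $U$. Hence
\begin{equation}\label{avg}
2^{|c|-|s|}\sum_{k\in\mathcal K}|\beta_{s,k}|\le C\cM_\tau F_s(x),\qquad
2^{|c|-|s|}\sum_{k\in\mathcal K}|\beta_{s,k}|^\tau\le C\bigl(\cM_\tau F_s(x)\bigr)^\tau .
\end{equation}
The first of these inequalities gives \eqref{loc1}.

Suppose that $|s|\le L$. Again because $c_a\le s_a$, Lemma \ref{L-Fr}(ii) applies to a constant multiple of each function $K\phi_{s,k}$. Multiplying by $2^{|c|}|\beta_{s,k}|$, summing over $k\in\mathcal K$ and using \eqref{avg}, we get \eqref{loc2}.

Suppose that $|c|\le L<|s|$. By Lemma \ref{L-Fr}(i), $2^{|c|}\mu_L(U)\le C$ and $\mu_L(\operatorname{supp}\phi_{s,k})\le C2^{-L}$. The supports of the $\phi_{s,k}$ have bounded overlap. So H\"older's inequality and \eqref{avg} give
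\begin{align*}
|E_c(g\,\mu_L)(x)|^\tau&\le C2^{|c|}\int_U|g|^\tau\,d\mu_L\\
&\le C2^{|c|-L}\sum_{k\in\mathcal K}|\beta_{s,k}|^\tau\le C2^{|s|-L}\bigl(\cM_\tau F_s(x)\bigr)^\tau .
\end{align*}
Together with \eqref{loc1}, this proves \eqref{loc2}.
\end{proof}

\subsection{A decomposition of the identity}

A {\it type} $\ta$ consists of an index $a\in\{1,\dots,d\}$ and numbers $h_b\in\{1,2,4,\dots\}$, $b\ne a$. To each type we attach
\[
h_a=\max\bigl(\{2h_b:b<a\}\cup\{h_b:b>a\}\bigr),\qquad H_\ta=\prod_{b\ne a}h_b,
\]
and we write $h=(h_1,\dots,h_d)$. Then
\begin{equation}\label{types}
|h|\le dh_a,\qquad H_\ta\le h_a^{d-1},\qquad\sum_\ta H_\ta^{-\e}<\infty\quad\text{for every }\e>0 .
\end{equation}
A {\it corner} of type $\ta$ is a vector $c\in\N^d$ such that $c_a$ is a multiple of $h_a$ and, for each $b\ne a$, $c_b$ is an odd multiple of $h_b$. For such a corner put
\begin{gather*}
B_{\ta,c}=\{s\in\N^d:\ c_b\le s_b<c_b+h_b,\ b=1,\dots,d\},\\
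P_{\ta,c}=\prod_{b\ne a}\bigl(E^{(b)}_{c_b}-E^{(b)}_{c_b-h_b}\bigr),\qquad
Q_{\ta,c}=\sum_{s\in B_{\ta,c}}q_s=\prod_{b=1}^d\bigl(I^{(b)}_{c_b+h_b-1}-I^{(b)}_{c_b-1}\bigr).
\end{gather*}
For a fixed type, the sets $B_{\ta,c}$ are pairwise disjoint. The operator $P_{\ta,c}$ does not depend on $c_a$. By the product formula and (I1), {\it each value $Q_{\ta,c}f(y)$ is a linear combination of at most $C$ values of $f$}, however large the set $B_{\ta,c}$ is.

\begin{lem}\label{L-dec}
For every $s\in\N^d$,
\[
q_s=\sum_{(\ta,c):\ s\in B_{\ta,c}}P_{\ta,c}\,E_c\,q_s ,
\]
and the sum is finite.
\end{lem}

\begin{proof}
For integers $0\le j<\sigma$, let $\kappa(j,\sigma)$ be the largest $h\in\{1,2,4,\dots\}$ such that $[j/h]\ne[\sigma/h]$. Comparing binary expansions, we see that for each power of two $h$:
\begin{itemize}
\item $\kappa(j,\sigma)=h$ if and only if $c-h\le j<c\le\sigma<c+h$ for an odd multiple $c$ of $h$;
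\item $\kappa(j,\sigma)\ge h$ if and only if $j<c\le\sigma<c+h$ for a positive multiple $c$ of $h$.
\end{itemize}

By (I3), $q_s=\sum_j\Delta_jq_s$, where $j\in\Z_+^d$ runs over the vectors with $j_b<s_b$ for all $b$. Assign a type to each such $j$ as follows. Let $a$ be the smallest index at which $\kappa(j_b,s_b)$ is maximal, and let $h_b=\kappa(j_b,s_b)$ for $b\ne a$. By the definition of $h_a$, the vector $j$ has a given type $\ta$ exactly when
\[
\kappa(j_b,s_b)=h_b\ \ (b\ne a)\qquad\text{and}\qquad\kappa(j_a,s_a)\ge h_a .
\]
Such vectors exist if and only if $s\in B_{\ta,c}$ for a corner $c$ of type $\ta$, and this corner is unique. They are then the vectors with $0\le j_a<c_a$ and $c_b-h_b\le j_b<c_b$ for $b\ne a$. The sum of $\Delta_j$ over them is $E^{(a)}_{c_a}P_{\ta,c}=P_{\ta,c}E_c$.
\end{proof}

\subsection{The algorithm and the number of points}

Given $n\in\N$, put
\[
L_\ta=n+\gamma\log_2H_\ta .
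\]
A corner $c$ of type $\ta$ is called
\begin{itemize}
\item {\it low} if $|c|\le n-|h|$;
\item {\it middle} if $n-|h|<|c|\le L_\ta$;
\item {\it high} if $|c|>L_\ta$.
\end{itemize}
We compute the terms with low corners exactly, apply the cubature formula to those with middle corners, and discard the rest:
\begin{equation}\label{alg}
A_nf=\sum_\ta\Bigl(\ \sum_{c\ \rm low}P_{\ta,c}E_cQ_{\ta,c}f+\sum_{c\ \rm middle}P_{\ta,c}E_c\bigl((Q_{\ta,c}f)\,\mu_{L_\ta}\bigr)\Bigr).
\end{equation}

Suppose that a type $\ta$ has a low or middle corner $c$. By \eqref{types},
\[
h_a\le c_a\le L_\ta\le n+(d-1)\log_2h_a .
\]
Hence $h_a\le Cn$ and $L_\ta\le Cn$. In particular, the sum \eqref{alg} is finite.

\begin{proof}[Proof of Theorem \ref{T1}(i)]
If $c$ is low, then $|s|\le n$ for all $s\in B_{\ta,c}$. So all the terms with low corners together use only the values of $f$ on the sparse grid $\bigcup_{|s|\le n}\prod_b(2^{-s_b}\Z/\Z)$. This grid has at most $C2^nn^{d-1}$ points.

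Now we count the middle corners of a type $\ta$. For $b\ne a$, the coordinate $c_b$ is a positive multiple of $h_b$ not exceeding $L_\ta$. This leaves at most $Cn^{d-1}/H_\ta$ choices of $(c_b)_{b\ne a}$. For each choice, $c_a$ is a multiple of $h_a$ in an interval of length $L_\ta-n+|h|$, which is at most $Ch_a$ by \eqref{types}. Thus there are at most $Cn^{d-1}/H_\ta$ middle corners.

Each of them requires the values of $Q_{\ta,c}f$ at no more than $C2^{L_\ta}=C2^nH_\ta^\gamma$ points, and each such value requires at most $C$ values of $f$. Since $\gamma<1$, the total is at most
\[
C\sum_\ta\frac{n^{d-1}}{H_\ta}\,2^nH_\ta^\gamma=C2^nn^{d-1}\sum_\ta H_\ta^{\gamma-1}\le C2^nn^{d-1}.\qedhere
\]
\end{proof}

\subsection{The error}

\begin{proof}[Proof of Theorem \ref{T1}(ii)]
Let $\|f\|_{W^r_p}\le1$. For $s\in B_{\ta,c}$ define
\[
e_{\ta,s}=\begin{cases}
0,&c\text{ low},\\
E_cq_sf-E_c\bigl((q_sf)\,\mu_{L_\ta}\bigr),&c\text{ middle},\\
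E_cq_sf,&c\text{ high}.
\end{cases}
\]
In all three cases
\begin{equation}\label{es}
|e_{\ta,s}|\le C\,\omega(|s|-L_\ta)\,\cM_\tau F_s .
\end{equation}
For middle corners this is \eqref{loc2}. For high corners it follows from \eqref{loc1}, because $|s|\ge|c|>L_\ta$ and so $\omega(|s|-L_\ta)\ge1$.

By Lemmas \ref{L-rep} and \ref{L-dec} and the definition \eqref{alg},
\begin{equation}\label{errsum}
f-A_nf=\sum_{l=d}^\infty\sum_\ta G_{\ta,l},\qquad
G_{\ta,l}=\sum_c\ \sum_{s\in B_{\ta,c},\ |s|=l}P_{\ta,c}\,e_{\ta,s}.
\end{equation}
For each $l$ the inner sums are finite, and the series over $l$ converges in $L_p$.

Fix $\ta$ and $l$. Write $c'=(c_b)_{b\ne a}$ and $P_{c'}=P_{\ta,c}$. Let $S(c')$ be the set of all $s$ with $|s|=l$ that belong to $B_{\ta,c}$ for a corner $c$ with the given $c'$. These sets are pairwise disjoint. A vector $s\in S(c')$ is determined by its coordinates $s_b$, $b\ne a$, so $S(c')$ has at most $H_\ta$ elements. We have
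\[
G_{\ta,l}=\sum_{c'}P_{c'}v_{c'},\qquad v_{c'}=\sum_{s\in S(c')}e_{\ta,s}.
\]
By \eqref{es} and the Cauchy--Schwarz inequality,
\[
\sum_{c'}|v_{c'}|^2\le C\,\omega(l-L_\ta)^2\,H_\ta\sum_{|s|=l}(\cM_\tau F_s)^2 .
\]
For each $b\ne a$ the intervals $[c_b-h_b,c_b)$ are pairwise disjoint, so Lemma \ref{L-LP} applies to the operators $P_{c'}$. Combining it with \eqref{FS} and \eqref{rep}, we obtain
\[
\|G_{\ta,l}\|_p\le C\,\omega(l-L_\ta)\,H_\ta^{1/2}\Bigl\|\Bigl(\sum_{|s|=l}F_s^2\Bigr)^{1/2}\Bigr\|_p\le C\,\omega(l-L_\ta)\,H_\ta^{1/2}\,2^{-rl}.
\]
Since $1/\tau<r<\ell-1$, we have $\sum_l\omega(l-L_\ta)2^{-rl}\le C2^{-rL_\ta}=C2^{-rn}H_\ta^{-\gamma r}$. Now \eqref{errsum}, \eqref{types} and the assumption $\gamma r>1/2$ give
\[
\|f-A_nf\|_p\le C2^{-rn}\sum_\ta H_\ta^{1/2-\gamma r}\le C2^{-rn}.\qedhere
\]
\end{proof}

\section{Proof of Theorem \ref{T2}}\label{S4}

\subsection{Upper bounds}

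Choose $r_1,r_2$ with $\max(1/p,1/2)<r_1<r<r_2$. Then choose $\gamma\in(1/(2r_1),1)$ and $\ell>r_2+1$. With these parameters, \eqref{main} holds for each of the three exponents $r_1,r,r_2$.

For large $m$, let $n$ be the largest integer for which the bound in Theorem \ref{T1}(i) does not exceed $m$. Then $2^{-n}\asymp m^{-1}(\log m)^{d-1}$ and $n\asymp\log m$. For bounded $m$ use the zero operator. Since $\|\cdot\|_q\le\|\cdot\|_p$, the upper bound in \eqref{W} follows from \eqref{main}.

Now let $p\ge2$ and $f\in\bH^r_p$, and put $f_l=\sum_{|u|=l}\delta_uf$. Minkowski's inequality in $L_{p/2}$ gives
\[
\|f_l\|_{W^{r_i}_p}\le C2^{(r_i-r)l}(l+1)^{(d-1)/2},\qquad i=1,2.
\]
The series $\sum_lf_l$ converges uniformly. Apply \eqref{main} to $f_l$, with the exponent $r_2$ for $l\le n$ and with the exponent $r_1$ for $l>n$. This gives
\begin{align*}
\|f-A_nf\|_p&\le C2^{-r_2n}\sum_{l\le n}2^{(r_2-r)l}(l+1)^{\frac{d-1}2}+C2^{-r_1n}\sum_{l>n}2^{(r_1-r)l}(l+1)^{\frac{d-1}2}\\
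&\le C2^{-rn}n^{\frac{d-1}2},
\end{align*}
which is the upper bound in \eqref{H}.

\subsection{Lower bounds}

This part is a standard argument. Let $F$ be one of the two classes. Let $\e_k$ be the entropy numbers of $F$ in $L_1$, that is, the infimum of those $\e$ for which $F$ can be covered by $2^k$ balls of radius $\e$. Let $g_k$ be the Gelfand numbers of the embedding into $L_1$:
\[
g_k=\inf_{\operatorname{codim}Y<k}\ \sup_{f\in F\cap Y}\|f\|_1 .
\]
If $f$ vanishes at all the sampling points, then $f$ and $-f$ give the same data. Hence
\begin{equation}\label{gel}
g_{m+1}\le\varrho^o_m(F,L_q)\le\varrho_m(F,L_q).
\end{equation}
We use two known results.

\begin{lem}[\cite{T89}; see also {\cite[Ch.~6]{DTU}}]\label{L-ent}
Let $r>0$ and $1<p<\infty$. Then $\e_k\ge c_0\,\varphi(k)$, where $\varphi(k)=k^{-r}(\log(k+1))^\beta$. Here $\beta=r(d-1)$ for $F=\bW^r_p$, and $\beta=(r+1/2)(d-1)$ for $F=\bH^r_p$.
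\end{lem}

\begin{lem}[\cite{Ca}]\label{L-Carl}
For every $\alpha>0$ and $N\in\N$,
\[
N^\alpha\e_N\le C(\alpha)\max_{k\le N}k^\alpha g_k .
\]
\end{lem}

By \eqref{gel} and the upper bounds already proved, $g_k\le C\varphi(k)$. Apply Lemma \ref{L-Carl} with $\alpha=r+1$ and $N=Km$, where $K\in\N$. The function $k^\alpha\varphi(k)$ increases, $g_k$ decreases, and $\varphi(Km)\ge K^{-r}\varphi(m)$. Therefore
\[
c_0K\,m^\alpha\varphi(m)\le(Km)^\alpha\e_{Km}\le C\max\bigl(m^\alpha\varphi(m),\ (Km)^\alpha g_{m+1}\bigr),
\]
with constants independent of $K$. Fix $K>C/c_0$. Then the maximum must be attained at the second term, so $g_{m+1}\ge c_0C^{-1}K^{-r}\varphi(m)$. By \eqref{gel}, this proves the lower bounds in \eqref{W} and \eqref{H}. \qed

\section{Proof of Theorem \ref{T3}}\label{S5}

Choose $\ell$ and $\gamma$ so that \eqref{main} holds for the given $p$ and $r$. Let $S_n=\sum_{|u|\le n}\delta_u$. The Littlewood--Paley theorem states that $\|g\|_p\asymp\|(\sum_u|\delta_ug|^2)^{1/2}\|_p$. It implies
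\begin{gather*}
\|S_ng\|_p\le C\|g\|_p,\qquad\|f-S_nf\|_p\le C2^{-rn}\|f\|_{W^r_p},\\
\|t\|_{W^r_p}\le C2^{rn}\|t\|_p\quad\text{for }t\in\Tr(Q_n).
\end{gather*}
Hence, by \eqref{main}, for $t\in\Tr(Q_n)$ and $k\in\N$,
\[
\|t-S_nA_{n+k}t\|_p=\|S_n(t-A_{n+k}t)\|_p\le C2^{-rk}\|t\|_p .
\]
Fix $k$, independent of $n$, so that $C2^{-rk}\le1/2$. Then the restriction $T$ of $S_nA_{n+k}$ to $\Tr(Q_n)$ is invertible, and $\|T^{-1}\|\le2$ in the $L_p$ norm. Put
\[
\Pi_n=T^{-1}S_nA_{n+k}.
\]
This operator reproduces $\Tr(Q_n)$. It uses at most $C2^{n+k}(n+k)^{d-1}\le C|Q_n|$ function values.

Let $g=f-S_nf$, so that $\|g\|_{W^r_p}\le\|f\|_{W^r_p}$. Since $f-\Pi_nf=g-\Pi_ng$,
\[
\|f-\Pi_nf\|_p\le\|g\|_p+C\|A_{n+k}g\|_p\le C\|g\|_p+C\|g-A_{n+k}g\|_p\le C2^{-rn}\|f\|_{W^r_p}.
\]
\qed

\section{Discussion}\label{S6}

Each of the analytic tools in Section \ref{S3} has a long history. Representations of $W^r_p$ through sampling operators, proved with the Peetre and Fefferman--Stein inequalities, are due to Byrenheid and Ullrich \cite{BU} and to Dinh D\~ung \cite{Du}. Frolov's formula \cite{Fr} is known to be optimal for the integration of functions from $\bW^r_p$ when $r>\max(1/p,1/2)$; see \cite{UU} and \cite[Ch.~8]{DTU}. Lemma \ref{L-loc} is a local form of that analysis. The dyadic splitting of the pairs $j<s$ in one variable is the device familiar from the Rademacher--Menshov theorem.

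The new step is to combine these tools through Lemma \ref{L-dec}. It matters there that the variable with the largest dyadic distance is not split further. If all $d$ variables were split, then about $\log n$ types would share each value of $H_\ta$, and the two series over types in Section \ref{S3} would no longer be bounded.

The proof of Theorem \ref{T-DKU} in \cite{DKU} applies to very general classes, but it is tied to the $L_2$ norm and only shows that good points exist. Our method is specific to mixed smoothness. In return, the points are given by formulas: they are a sparse grid together with small dyadic clusters around the nodes of dilated copies of one lattice. The same points and the same operator serve for all $1<p<\infty$ and for all $r$ in the range of Theorem \ref{T1}.

Theorem \ref{T3} and Proposition \ref{P-MZ} separate the two problems of the introduction. For $p>2$, a number of points proportional to $|Q_n|$ is enough for optimal recovery by polynomials from $\Tr(Q_n)$. No set of that size discretizes their $L_p$ norm in the sense of \eqref{MZ}.

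For $1<p<q\le2$ and for $2\le p<q<\infty$, Smolyak's algorithm is known to be optimal among linear methods \cite{BU}. Together with Theorem \ref{T2}, this gives
\[
\varrho_m(\bW^r_p,L_q)\asymp\Bigl(\frac{(\log m)^{d-1}}m\Bigr)^{r-(1/p-1/q)_+},\qquad r>\max(1/p,1/2),
\]
for all $1<p,q<\infty$ except when $p<2<q$. We do not treat that case, nor the problem of $\varrho_m(\bW^r_p,L_p)$ at the endpoints $p=1$ and $p=\infty$. For $1<p\le2$ our assumption on $r$ is simply the condition $r>1/p$ for the embedding into $C(\T^d)$. For $p>2$ it leaves out the range $1/p<r\le1/2$, where no choice of $\gamma$ makes both series over types converge.

\begin{thebibliography}{99}

\bibitem{BU} G. Byrenheid and T. Ullrich, Optimal sampling recovery of mixed order Sobolev embeddings via discrete Littlewood--Paley type characterizations, Anal. Math. 43 (2017), 133--191.

\bibitem{Ca} B. Carl, Entropy numbers, $s$-numbers, and eigenvalue problems, J. Funct. Anal. 41 (1981), 290--306.

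\bibitem{DK} F. Dai and E. Kosov, Weighted empirical approximation of $L_p$ norms for $p\in(1,2)$, arXiv:2612.02223.

\bibitem{DPSTT} F. Dai, A. Prymak, A. Shadrin, V. Temlyakov and S. Tikhonov, Entropy numbers and Marcinkiewicz-type discretization, J. Funct. Anal. 281 (2021), 109090.

\bibitem{DT} F. Dai and V. Temlyakov, A survey on sampling recovery, arXiv:2601.08787.

\bibitem{Da} I. Daubechies, Ten Lectures on Wavelets, SIAM, 1992.

\bibitem{DKU} M. Dolbeault, D. Krieg and M. Ullrich, A sharp upper bound for sampling numbers in $L_2$, Appl. Comput. Harmon. Anal. 63 (2023), 113--134.

\bibitem{Du} Dinh D\~ung, B-spline quasi-interpolation sampling representation and sampling recovery in Sobolev spaces of mixed smoothness, Acta Math. Vietnam. 43 (2018), 83--110.

\bibitem{DTU} Dinh D\~ung, V. Temlyakov and T. Ullrich, Hyperbolic Cross Approximation, Birkh\"auser, 2018.

\bibitem{FS} C. Fefferman and E. M. Stein, Some maximal inequalities, Amer. J. Math. 93 (1971), 107--115.

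\bibitem{Fr} K. K. Frolov, Upper error bounds for quadrature formulas on function classes, Dokl. Akad. Nauk SSSR 231 (1976), 818--821.

\bibitem{KU1} D. Krieg and M. Ullrich, Function values are enough for $L_2$-approximation, Found. Comput. Math. 21 (2021), 1141--1151.

\bibitem{KU2} D. Krieg and M. Ullrich, Approximation of functions: optimal sampling and complexity, arXiv:2602.02066.

\bibitem{MSS} A. Marcus, D. A. Spielman and N. Srivastava, Interlacing families II: Mixed characteristic polynomials and the Kadison--Singer problem, Ann. of Math. 182 (2015), 327--350.

\bibitem{Me} Y. Meyer, Wavelets and Operators, Cambridge University Press, 1992.

\bibitem{NSU} N. Nagel, M. Sch\"afer and T. Ullrich, A new upper bound for sampling numbers, Found. Comput. Math. 22 (2022), 445--468.

\bibitem{NUU} V. K. Nguyen, M. Ullrich and T. Ullrich, Change of variable in spaces of mixed smoothness and numerical integration of multivariate functions on the unit cube, Constr. Approx. 46 (2017), 69--108.

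\bibitem{RR} V. Reis and T. Rothvoss, Linear-size $\ell_1$ sparsifiers, arXiv:2606.28147.

\bibitem{Sm} S. A. Smolyak, Quadrature and interpolation formulas for tensor products of certain classes of functions, Dokl. Akad. Nauk SSSR 148 (1963), 1042--1045.

\bibitem{T85} V. N. Temlyakov, Approximate recovery of periodic functions of several variables, Mat. Sb. 128 (1985), 256--268.

\bibitem{T89} V. N. Temlyakov, Estimates of the asymptotic characteristics of classes of functions with bounded mixed derivative or difference, Trudy Mat. Inst. Steklov. 189 (1989), 138--168.

\bibitem{T21} V. N. Temlyakov, On optimal recovery in $L_2$, J. Complexity 65 (2021), 101545.

\bibitem{UU} M. Ullrich and T. Ullrich, The role of Frolov's cubature formula for functions with bounded mixed derivative, SIAM J. Numer. Anal. 54 (2016), 969--993.

\end{thebibliography}

\end{document}
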